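# Vanishing and exponents of the Nil groups of finite groups, and Whitehead groups of crystallographic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for every finite group $G$ and every integer $n$, whether the Nil group $NK_n(\mathbb ZG)$ vanishes. For $n=0,1$ its exponent is exactly $|G|$ divided by the product of the primes dividing $|G|$. In higher degrees the exponent can grow exponentially with $n$. We deduce that the Whitehead group of a crystallographic group of any dimension, or of a hyperbolic group, is finitely generated if and only if the group contains no $F\times\mathbb Z$ with $|F|$ the square of a prime. We also determine the Whitehead groups of all 219 three-dimensional crystallographic groups.

## 1. Introduction

For a finite group $G$ with an automorphism $\alpha$, put
$$NK_n(\mathbb ZG,\alpha)=\ker\big(K_n(\mathbb ZG_\alpha[t])\to K_n(\mathbb ZG)\big).$$
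We omit $\alpha$ when it is the identity. If a group $\Gamma$ satisfies the Farrell–Jones conjecture, then by [Ba]
$$K_n(\mathbb Z\Gamma)\cong H_n^\Gamma(E_{\mathcal{FIN}}\Gamma;\mathbf K)\oplus \mathrm{Nil}_n(\Gamma),\qquad \mathrm{Nil}_n(\Gamma)=H_n^\Gamma(E_{\mathcal{VC}}\Gamma,E_{\mathcal{FIN}}\Gamma;\mathbf K).$$
The second summand is assembled from the groups $NK_*(\mathbb ZG,\alpha)$.

Farley and Ortiz [FO] computed both summands, for $n\le1$, for 73 of the 219 three-dimensional crystallographic groups. Their answer involves two undetermined groups, $NK_1(\mathbb ZD_4)$ and $NK_1(\mathbb ZD_6)$, where $D_k$ is dihedral of order $2k$. They ask about the remaining groups and about higher dimensions.

### Previous results

- $NK_n(\mathbb ZG,\alpha)$ vanishes for $n<0$ [FJ], and for $n\le1$ when $|G|$ is square-free [Ha, JPR].
- For abelian $G$ and $\alpha=1$ the converse holds. This is due to Bass–Murthy [BM] for $n=0$ and to Nicholson [Ni], completing work of Martin and Weibel, for $n=1$. Nonvanishing of $NK_2$ is known for certain classes of groups [JP].
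- Weibel [We1] showed that $NK_1(\mathbb ZD_4)$ has exponent 2 or 4.
- If $|G|_p=p^a$, the $p$-part of $NK_0(\mathbb ZG)$ is killed by any power of $p$ that is at least $ap^a$ [CdS, HL].
- Chinburg, Pappas and Taylor, with an appendix by Morrow [CPT], proved that every $NK_n(\mathbb ZG,\alpha)$ has finite exponent. For $\alpha=1$ they bound its $p$-part by $\exp(G)_p^{\,n+3}|G|_p\,p^{a(p,n)+3}$, where $a(p,n)=0$ for $p\ge 3+n/2$. They pose the problem of finding bounds for general $\alpha$.

### New results

Put $\nu(G)=|G|/\prod_{p\mid |G|}p$.

**Theorem A.** $NK_n(\mathbb ZG)=0$ if and only if $G=1$, or $n<0$, or $n\le 1$ and $|G|$ is square-free. For $n=0,1$ and any $\alpha$, $NK_n(\mathbb ZG,\alpha)=0$ if and only if $|G|$ is square-free.

**Theorem B.**

1. The groups $NK_0(\mathbb ZG,\alpha)$ and $NK_1(\mathbb ZG)$ have exponent exactly $\nu(G)$.
2. The exponent of $NK_1(\mathbb ZG,\alpha)$ is a multiple of $\nu(G)$ and divides $\nu(G)^2$. It equals $\nu(G)$ if no element of $G$ has order the cube of a prime.
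3. Let $A\ne1$ be an abelian $p$-subgroup of $G$, of exponent $q$. For each $i\ge0$, both $NK_{2i}(\mathbb ZG)$ and $NK_{2i+1}(\mathbb ZG)$ contain an element of $p$-power order at least
$$\frac{|A|}{p}\cdot\frac{(q/p)^i}{(i!)_p}.$$
4. If $p^s$ kills $NK_n(\mathbb ZC)$ for every cyclic $p$-subgroup $C\le G$, then $p^s\nu(G)_p$ kills the $p$-part of $NK_n(\mathbb ZG,\alpha)$.

By (3), the exponent grows exponentially with $n$ once $G$ has an element of order 8, or of order $p^2$ with $p$ odd. By (4) and the bound of [CPT] for cyclic groups, their bound quoted above holds unchanged for every $\alpha$.

**Theorem C.** Let $\Gamma$ be a finitely generated virtually abelian group or a hyperbolic group. The following are equivalent:

1. $Wh(\Gamma)$ is finitely generated;
2. $\widetilde K_0(\mathbb Z\Gamma)$ is finitely generated;
3. $\mathrm{Nil}_0(\Gamma)=\mathrm{Nil}_1(\Gamma)=0$;
4. $\Gamma$ has no subgroup $F\times\mathbb Z$ with $|F|$ the square of a prime.

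The exponent of $\mathrm{Nil}_0(\Gamma)$ is the least common multiple of the numbers $\nu(F)$, taken over finite $F$ with $F\times\mathbb Z\le\Gamma$.

Write $B^{(\infty)}$ for a countably infinite direct sum of copies of $B$.

**Corollary D.** The group $NK_1(\mathbb ZD_4)$ has exponent 4, and $NK_1(\mathbb ZD_6)\cong(\mathbb Z/2)^{(\infty)}$. For every three-dimensional crystallographic group $\Gamma$,
$$Wh(\Gamma)\cong \mathrm{Nil}_0(\Gamma)\cong
\begin{cases}
0&\text{if no subgroup of order 4 fixes a line pointwise},\\
(\mathbb Z/2\oplus\mathbb Z/4)^{(\infty)}&\text{if a subgroup } D_4\text{ fixes a line pointwise},\\
(\mathbb Z/2)^{(\infty)}&\text{otherwise.}
\end{cases}$$

We do not determine the isomorphism type of every Nil group, the exact exponent for $n\geq2$, or whether the last hypothesis in B(2) can be dropped.

### Method

Following Geisser–Hesselholt [GH], we compare the group ring with a regular order using topological cyclic homology. This shows that, componentwise and up to finite groups, the Nil spectrum is the homotopy orbit spectrum of a large cyclic group $C$ acting on another Nil spectrum $E$. The surjection $\pi_1(E_{hC})\to H_1(C;\pi_0E)$ then turns classes in $NK_0$ into classes in $NK_1$. In higher degrees we replace $C$ by a circle.

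We also use the Oliver–Taylor logarithm [Ol], Farrell–Hsiang induction as in [HL], and the calculation of [BHM]. The classes in odd degrees are modelled on the elements $dV^kx$ of the de Rham–Witt complex.

## 2. Nil groups as topological cyclic homology

Fix a prime $p$. K-theory is nonconnective. A *cyclotomic spectrum* is a bounded below, $p$-complete spectrum $E$ with an $S^1$-action and an equivariant Frobenius $\varphi:E\to E^{tC_p}$. As in [NS],
$$TC(E)=\operatorname{fib}(\mathrm{can}-\varphi:E^{hS^1}\to E^{tS^1}).$$
We $p$-complete $THH$, $TC$, and colimits and tensor products of cyclotomic spectra. We use the following facts.

- **(T1)** $TC$ commutes with colimits of connective cyclotomic spectra [CMM, §2].
- **(T2)** A nullhomotopy of $\varphi$ identifies $TC(E)$ with $\Sigma E_{hS^1}$. This follows from the norm sequence.
- **(T3)** The fibre of the trace $K\to TC$ is invariant under nilpotent extensions of rings and takes Milnor squares to cartesian squares [GH; LT, §3].
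- **(T4)** $THH(\mathbb Z_pH)=THH(\mathbb Z_p)\otimes\mathbb S[LBH]$. The Frobenius on the free loop space $LBH$ comes from $p$-fold iteration of loops [NS, §IV.3].

Let $V$ be a group with a nonzero homomorphism $\deg:V\to\mathbb Z$ whose kernel $G$ is finite. Then $V=G\rtimes_\alpha\langle t\rangle$ with $\deg t>0$. Put $V(r)=\deg^{-1}(r\mathbb Z)$ and
$$\mathcal N(V)=\operatorname{cofib}\big(K(\mathbb Z_pG)_{h\mathbb Z}\to K(\mathbb Z_pV)\big),\qquad \mathcal N_n(V)=\pi_n\mathcal N(V).$$
By the twisted Bass–Heller–Swan theorem [LS], this cofibre sequence splits and
$$\mathcal N_n(V)=NK_n(\mathbb Z_pG,\alpha)\oplus NK_n(\mathbb Z_pG,\alpha^{-1}).\tag{2.1}$$
The summands come from the subrings of nonnegative and nonpositive degree. They are isomorphic, because these subrings are opposite rings. The group $NK_n(\mathbb Z_pG,\alpha)$ is the $p$-primary part of $NK_n(\mathbb ZG,\alpha)$, by the usual localization argument (see [Gr]). It vanishes for $n<0$ [FJ] and has finite exponent [CPT, §1.4]. In particular, $\mathcal N(V)$ is connective and $p$-complete.

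**Proposition 2.1.** There is a connective cyclotomic spectrum $X=\bigoplus_{w\ne0}X_w$ with the following properties.

1. The Frobenius multiplies the weight $w$ by $p$, and each $X_w$ has finite homotopy groups.
2. $\mathcal N(V)\simeq\Sigma^{-1}TC(X)$.
3. The maps $\mathcal N(V(r))_{hV/V(r)}\to\mathcal N(V)$ are induced by the inclusions $\bigoplus_{r\mid w}X_w\to X$, compatibly in $r$.

*Proof.* Let $\Lambda=\mathbb Z_pG$, with radical $J$. Replace $\Lambda$ by the left order of its radical, and repeat. At each step the old radical is a topologically nilpotent left ideal of the new order, so it lies in the new radical. The process ends at a hereditary order $\mathfrak H$ [Re, §39]. This order is $\alpha$-invariant, and its radical $J'$ contains $J$. Consider the square
$$\begin{array}{ccc}\Lambda&\to&\mathfrak H\\ \downarrow&&\downarrow\\ \Lambda/J&\to&\mathfrak H/J'.\end{array}$$
For large $k$, it differs by nilpotent ideals from the Milnor square defined by the common ideal $p^k\mathfrak H$. This remains true after applying $R\mapsto R_\alpha[t^{\pm1}]$. By (T3), its total fibres in $K$ and in $TC$ agree after $p$-completion, both before and after adjoining $t^{\pm1}$. The three rings other than $\Lambda$ are regular noetherian, so they have no Nil terms.

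We have
$$THH(R_\alpha[t^{\pm1}])=\bigoplus_jTHH(R;Rt^j)_{h\langle t\rangle}.$$
Give the $j$th summand weight $\deg t^j$. The summand of weight zero is $THH(R)_{h\mathbb Z}$. Let $X_w$ be the weight $w$ part of the cofibre of the map of relative theories
$$THH(\Lambda_\alpha[t^{\pm1}],J)\to THH(\mathfrak H_\alpha[t^{\pm1}],J').$$
Then (2) follows.

For each of the four rings, the homotopy groups of $THH(R;Rt^j)$ are finitely generated over $\mathbb Z_p$. Rationally they are the Hochschild homology groups of $R[1/p]$ over $\mathbb Q_p$. Since $\Lambda[1/p]=\mathfrak H[1/p]$, we get (1).

Finally, write $V(r)=G\rtimes\langle t^k\rangle$ and use the same four rings. Their $THH$ becomes $\bigoplus_{k\mid j}THH(R;Rt^j)_{h\langle t^k\rangle}$. Taking $\mathbb Z/k$-orbits gives the summands of weight divisible by $r$. Now (T1) gives (3). ∎

Group the weights according to the prime-to-$p$ part $m$ of $|w|$. This splits $X$ as a cyclotomic spectrum, so
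$$\mathcal N_n(V)=\bigoplus_{p\nmid m}\mathcal N_n(V)^{(m)}.\tag{2.2}$$
No completion is needed, since the exponent is finite. For $p\nmid r$, the image of induction from $V(r)$ is the sum of the components with $r\mid m$.

## 3. Upper bounds

Let $\bar V$ be a finite quotient of $V$. Tensoring with lattices makes $\mathcal N_n(V)$ a module over $G_0(\mathbb Z_p\bar V)$. By Swan's theorem [CR, 39.10], this ring is the representation ring of $\bar V$ over $\mathbb Q_p$. The permutation module $[V/H]$ acts as $\operatorname{Ind}_H^V\operatorname{Res}_H^V$. Thus identities between permutation characters give identities between these operators.

Call $V$ *reduced* if $P=\ker\deg$ is a $p$-group on which $V$ acts through a $p$-group.

**Lemma 3.1.** An integer that kills $\mathcal N_n(H)$ for all reduced subgroups $H\le V$ of finite index also kills $\mathcal N_n(V)$.

*Proof.* Fix a component $m$ in (2.2). Choose a central element $z_0$ of positive degree, and put $c=[V:\langle z_0\rangle]$. Let $z=z_0^s$, where $s$ is the product of $\ell^k$ over the primes $\ell\ne p$ dividing $|G|$, and $k$ is large.

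By Solomon's induction theorem, $\mathcal N_n(V)$ is generated by induction from subgroups $H\ni z$ for which $H/\langle z\rangle$ is $p$-hyperelementary. This means that it has a cyclic normal $p'$-subgroup of $p$-power index. If $H\cap G$ is a $p$-group, it commutes with that cyclic subgroup, so $H$ is reduced.

Otherwise some $\ell\neq p$ divides $|H\cap G|$. The Sylow $\ell$-subgroup of $H/\langle z\rangle$ is cyclic, so $(H\cap\langle z_0\rangle)/\langle z\rangle$ has order prime to $\ell$. For $h\in H$ we have $h^c\in\langle z_0\rangle$, and hence $\ell^k\mid c\deg h$. As $k$ is large, $H\subset V(\ell^j)$ for some $j$ with $\ell^j\nmid m$. So induction from $H$ has zero $m$th component. ∎

**Lemma 3.2.** Let $V=P\rtimes\langle t\rangle$ be reduced, with $P\ne1$, and let $V'=P\rtimes\langle t^p\rangle$. Let $I$ be the group of virtual characters spanned by the $[V/H]$ with $P\not\subset H$. Then $p-[V/V']\in I$. If $P$ is not cyclic, then $p\in I$.

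*Proof.* Suppose that $V$ acts affinely on $\mathbb F_p^2$. A collineation of a finite projective plane fixes equally many points and lines, so
$$[\text{directions}]-1=[\text{affine lines}]-[\text{affine points}].\tag{3.1}$$

Choose a $V$-invariant subgroup $M<P$ of index $p$, and let $V$ act by translations on its quotient $P/M\times\mathbb Z/p$. The left side of (3.1) is $p$. The only orbit on the right whose stabilizer contains $P$ is one family of parallel lines, isomorphic to $V/V'$. This proves the first assertion.

If $P$ is not cyclic, it has a $V$-invariant quotient $\mathbb F_p^2$. Let $P$ act on it by translations and $t$ linearly. The right side of (3.1) lies in $I$. The left side is $p$ if $t$ acts trivially, and $[V/V']$ otherwise. In both cases $p\in I$. ∎

**Lemma 3.3.** Let $C=\langle g\rangle$ have order $p^a$ with $a\ge1$, and let $\sigma$ be an automorphism of $p$-power order. Then $p^{a-1}$ kills $NK_0(\mathbb Z_pC,\sigma)$ and $NK_1(\mathbb Z_pC)$. If $a\le2$, it also kills $NK_1(\mathbb Z_pC,\sigma)$.

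*Proof.* Put $\Lambda=\mathbb Z_pC$. Its maximal order is $\mathfrak M=\prod_{j=0}^a\mathcal O_j$, where $\mathcal O_j=\mathbb Z_p[\zeta_{p^j}]$ has maximal ideal $\mathfrak m_j$. Put
$$\mathfrak f_0=p^a\mathcal O_0,\qquad \mathfrak f_j=p^{a-j}(\zeta_p-1)\mathcal O_j\quad(j\ge1).$$
The ideal $\mathfrak f=\prod\mathfrak f_j$ lies in $\Lambda$. Indeed, its factors are generated over $\Lambda$ by $\sum_{h\in C}h$ and by the elements $(g^{p^{j-1}}-1)\sum_{h\in\langle g^{p^j}\rangle}h$. We claim that
$$\binom{p^{a-1}}k\mathfrak m_j^k\subset\mathfrak f_j\qquad(1\le k\le p^{a-1}).\tag{3.2}$$
If $p^s$ exactly divides $k$, the binomial coefficient has valuation $a-1-s$. For $j=0$, use $k\ge s+1$. For $j\ge1$, use $k\ge p^s$ and put $r=s-j+1$. The claim becomes $(p^r-1)/(p-1)\ge r$, which holds for every integer $r$.

*Degree 0.* The Mayer–Vietoris sequence shows that $NK_0(\Lambda,\sigma)$ is a quotient of $\bigoplus_jNK_1(\mathcal O_j/\mathfrak f_j,\sigma)$. Elements of these groups are represented by units $1+b$, with $b$ in the nilpotent ideal generated by $\mathfrak m_j$. By (3.2), $(1+b)^{p^{a-1}}=1$.

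*Degree 1, untwisted.* We use Martin's argument, as presented in [Ni, §4]. Since $\mathfrak M$ is a product of quotients of $\Lambda$, we have $\Omega_{\mathfrak M/\Lambda}=0$. So excision holds for relative $K_1$ [Sw], and
$$NK_1(\Lambda,\mathfrak f)\cong NK_1(\mathfrak M,\mathfrak f)\cong NK_2(\mathfrak M/\mathfrak f).$$
The map $NK_1(\Lambda/\mathfrak f)\to NK_1(\mathfrak M/\mathfrak f)$ is an inclusion of groups of units, and $NK_1(\mathfrak M)=0$. Hence $NK_1(\Lambda)$ is a quotient of $NK_2(\mathfrak M/\mathfrak f)$.

The elements of $NK_2(\mathcal O_j/\mathfrak f_j)$ are sums of Dennis–Stein symbols $\langle c,b\rangle$ with $b\in\mathfrak m_j[t]$. These satisfy $\langle c,b\rangle+\langle c,b'\rangle=\langle c,b+b'-cbb'\rangle$ [We2, III.5.11]. By (3.2),
$$p^{a-1}\langle c,b\rangle=\Big\langle c,\ \sum_{k\ge1}\binom{p^{a-1}}kb^k(-c)^{k-1}\Big\rangle=0.$$

*Degree 1, twisted.* If $a=1$, then $\sigma=1$. If $a=2$, then $\Lambda$ is the pullback of the two surjections from $\mathbb Z_pC_p$ and $\mathcal O_2$ onto $\mathbb F_pC_p=\mathcal O_2/\mathfrak f_2$. Its Mayer–Vietoris sequence therefore extends to $K_2$. As $\sigma$ acts trivially on $C_p$ and $NK_1(\mathbb Z_pC_p)=0$, the group $NK_1(\Lambda,\sigma)$ is a quotient of the untwisted $NK_2(\mathcal O_2/\mathfrak f_2)$. That group is killed by $p$. ∎

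**The upper bounds in Theorem B.** By Lemma 3.1 we may assume that $V$ is reduced. If $P$ is not cyclic, Lemma 3.2 shows that $p\,\mathcal N_n(V)$ is induced from reduced subgroups with smaller finite part. By induction on $|P|$, Lemma 3.3 gives the bound $\nu(G)_p$ in degree 0. It gives the same bound in degree 1 when there is no element of order $p^3$.

For untwisted $NK_1$, the $p$-part of $NK_1(\mathbb ZG)$ is generated by homomorphic images of the groups $NK_1(\mathbb ZP)$, where $P$ runs over the $p$-subgroups [HL, Theorem A]. If $P$ is not cyclic, apply (3.1) to a quotient $\mathbb F_p^2$ of $P$. Every stabilizer is again a direct product with $\langle t\rangle$, so the same induction applies.

For B(4), the induction reduces us to cyclic $P\neq 1$. We claim that $p^s|[V,P]|$ then kills $\mathcal N_n(V)$. If $[V,P]=1$, this is the hypothesis. Otherwise, passing to $V'$, or to a subgroup not containing $P$, lowers the order of this commutator subgroup by a factor of at least $p$. So the claim follows by induction from Lemma 3.2. Since $|[V,P]|\le|P|/p$, this proves B(4). It also gives the bound $\nu(G)^2$ in B(2). ∎

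## 4. Detecting classes in degree zero

**Lemma 4.1.** For each finite group $G$ of order divisible by $p$, there are elements $x_j\in NK_0(\mathbb Z_pG)$, $j\ge0$, fixed by $\operatorname{Aut}G$. For every finite $G$ there are homomorphisms $\psi_j:NK_0(\mathbb Z_pG)\to\mathbb Q_p/\mathbb Z_p$. They have the following properties.

1. The $\psi_j$ commute with injective group homomorphisms.
2. The $\psi_j$ vanish on the image of $t\mapsto t^r$ if $r$ is not a power of $p$.
3. $\psi_j(x_j)=p/|G|$, and $\psi_k(x_j)=0$ for $k<j$.

*Proof.* Let $R=\mathbb Z_pG\langle t\rangle$ be the $p$-adic completion of $\mathbb Z_pG[t]$. Lifting idempotents gives $K_0(R)=K_0(\mathbb Z_pG)$, and $\mathbb Q_pG$ is regular. The Mayer–Vietoris sequence of the arithmetic square therefore gives
$$NK_0(\mathbb Z_pG)=\operatorname{coker}\big(K_1(R,t)\to K_1(R[1/p],t)\big).$$

On power series with coefficients in $HH_0(\mathbb Q_pG)$, define $\Phi(gt^n)=g^pt^{pn}$. Consider the Oliver–Taylor homomorphism
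$$u\longmapsto(1-\Phi/p)\operatorname{tr}\log u.$$
We recall why it has integral coefficients when $u=1-B$ and $B$ is a matrix over $t\mathbb Z_pG[[t]]$. It suffices to show that
$$\operatorname{tr}B^{pn}\equiv\Phi\operatorname{tr}B^n\pmod{pn}.$$
Expand $\operatorname{tr}B^n$ as a sum over cyclic words in the monomials of $B$. A primitive word of length $d\mid n$ and value $c\gamma$, with $c\in\mathbb Z_p$, contributes $d\,c^{n/d}\gamma^{n/d}$. For $d\mid n$, use $c^{pn/d}\equiv c^{n/d}\pmod{pn/d}$. If $d\mid pn$ and $d\nmid n$, then $d\in pn\mathbb Z_p$. The congruence follows.

Let $\psi_j$ be the coefficient of $1\cdot t^{p^j}$, taken modulo $\mathbb Z_p$. Let $x_j$ be the class of $1+p\,e_Gt^{p^j}$, where $e_G=|G|^{-1}\sum_gg$. The three properties are immediate. ∎

In particular, if $p^2$ divides $|G|$, the $\psi_k$ distinguish the infinitely many elements $(\nu(G)_p/p)\,x_j$.

## 5. From degree zero to degree one

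Let $\deg:Z\to\mathbb Z$ be a surjection of groups, and let $z_0\in Z$ be central of positive degree. Let $Y$ be a finite $Z$-CW complex in which every stabilizer contains $\langle z_0\rangle$ with finite index.

Write $\mathbf H^Z$ for the equivariant homology theory with $\mathbf H^Z(Z/V)=K(\mathbb Z_pV)$. Let $Z$ act on $\mathbb R$ by translation through $\deg$, and put
$$\mathcal N(Y)=\operatorname{cofib}\big(\mathbf H^Z(Y\times\mathbb R)\to\mathbf H^Z(Y)\big).$$
Then $\mathcal N(Z/V)=\mathcal N(V)$. We use the same notation for products of $Y$ with other $Z$-complexes. All these spectra are connective and have $p$-primary homotopy groups.

For $p\nmid s$, let $\epsilon_s$ be $1/s$ times the operator given by the permutation module $[\mathbb Z/s]$. That operator is transfer followed by projection for $Y\times\mathbb Z/s\to Y$, and is natural in $Y$; see [BL]. We have $\epsilon_s\epsilon_{s'}=\epsilon_{\operatorname{lcm}(s,s')}$, and the image of $\epsilon_s$ is the image of $\mathcal N_*(Y\times\mathbb Z/s)$. For a module $M$ over these idempotents, put
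$$M^{(m)}=\epsilon_mM\Big/\sum_s\epsilon_sM,$$
where $s$ runs over the proper multiples of $m$ prime to $p$. This is an exact functor, and $M^{(m)}$ is naturally a quotient of $M$. For $M=\mathcal N_n(V)$ it agrees with (2.2).

Let $r=mp^k$, and let $U_r$ be a contractible free $\mathbb Z/r$-complex.

**Lemma 5.1.** The map $\mathcal N_n(Y\times U_r)^{(m)}\to\mathcal N_n(Y)^{(m)}$ has finite kernel and cokernel for every $n$.

*Proof.* By induction on cells we may take $Y=Z/V$. By Proposition 2.1, the map is then induced by a map of spectra with cofibre
$$\Sigma^{-1}TC\Big(\bigoplus_{j<k}(X_{mp^j}\oplus X_{-mp^j})\Big).$$
The cyclotomic spectrum in parentheses has a finite filtration with quotients $X_w$, on which the Frobenius is null. By (T2), the cofibre has finite homotopy groups. ∎

Take $z=z_0^{p^b}$ and $r=\deg z=mp^k$. Then $\deg^{-1}(r\mathbb Z)=W\times\langle z\rangle$, where $W=\ker\deg$. The stabilizers of this subgroup on $Y$ are the groups $F\times\langle z\rangle$ with $F=W_y$ finite. By (2.1),
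$$\mathcal N_0(Y\times\mathbb Z/r)=H_0^W\big(Y;NK_0(\mathbb Z_p[-])\big)^{\oplus2}.$$
The exponent of this group is finite and independent of $b$. Choose $b$ so that $p^b$ kills it, and put
$$M=M_+\oplus M_-=\mathcal N_0(Y\times\mathbb Z/r)^{(m)},\qquad A_n=\mathcal N_n(Y\times U_r)^{(m)}.$$

The group $Z$ acts on $M$ through $\mathbb Z/r$, and $z_0$ acts trivially. So the norm element of $\mathbb Z/r$ acts as a multiple of $p^b$, that is, as zero. Hence $H_1(\mathbb Z/r;M)=M^Z$. Since $\mathcal N(Y\times U_r)=\mathcal N(Y\times\mathbb Z/r)_{h\mathbb Z/r}$, the homotopy orbit spectral sequence gives
$$A_0\cong M_Z,\qquad A_1\twoheadrightarrow M^Z.\tag{5.1}$$
By Lemma 4.1, the $\psi_j$ define $Z$-invariant homomorphisms $M_+\to\mathbb Q_p/\mathbb Z_p$.

**The lower bounds in B(1) and B(2).** Suppose that $p^2$ divides $|G|$, and put $c=\nu(G)_p/p$. Take $Z=G\rtimes_\alpha\mathbb Z$ and let $Y$ be a point. The elements $x_j$ lie in $M^Z$, and the $\psi_k$ show that both $cM^Z$ and $cM_Z$ are infinite. By (5.1) and Lemma 5.1, $c\,\mathcal N_n(Z)$ is infinite for $n=0,1$. Now apply (2.1). This completes B(1), B(2), and Theorem A for $n\le1$. ∎

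### Proof of Theorem C

The Farrell–Jones conjecture holds for $\Gamma$ [Qu, BLR]. The groups $H^\Gamma_n(E_{\mathcal{FIN}}\Gamma;\mathbf K)$ are finitely generated, since $E_{\mathcal{FIN}}\Gamma$ has a finite model. The groups $\mathrm{Nil}_n(\Gamma)$ are torsion.

By [DQR], the family $\mathcal{VC}$ may be replaced by the family of finite groups and groups $F\rtimes\mathbb Z$ with $F$ finite. Each $F\rtimes\mathbb Z$ contains $F\times\mathbb Z$. So Theorem B and the equivariant Atiyah–Hirzebruch spectral sequence give (4)⇒(3) and the upper bound for the exponent. Clearly (3) implies (1) and (2).

It remains to prove the following statement. If $F\times C\le\Gamma$, with $C$ infinite cyclic and $p^2$ dividing $|F|$, then $c\,\mathrm{Nil}_0(\Gamma)_{(p)}$ and $\mathrm{Nil}_1(\Gamma)_{(p)}$ are infinite, where $c=\nu(F)_p/p$.

Let $N$ be the commensurator of $C$. In both cases of the theorem it is finitely generated and virtually abelian. By the Lück–Weiermann pushout [LW, Theorem 2.3], $\mathrm{Nil}_n(\Gamma)$ has the direct summand
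$$H_n^N(E_{\mathcal G}N,E_{\mathcal{FIN}}N;\mathbf K),\tag{5.2}$$
where $\mathcal G$ consists of the subgroups that are finite or commensurable with $C$.

Let $T$ be a normal free abelian subgroup of finite index in $N$. Choose an $N$-invariant complement in $T\otimes\mathbb Q$ to the line determined by $C$. This gives a proper cocompact affine action of $N$ on a product $Y\times\mathbb R$, in which $Y$ is a finite model for $E_{\mathcal G}N$.

Let $Z\le N$ be the subgroup that preserves the orientation of $\mathbb R$. It acts on $\mathbb R$ through a surjection $\deg:Z\to\mathbb Z$. An element $z_0\in T\cap C$ of positive degree is central in $Z$. So we are in the setting above. Moreover $F\le W$, and $F$ fixes a point of $Y$.

The images of the elements $x_j\in NK_0(\mathbb Z_pF)$ show that $c\,(M_+)_Z$ is infinite. It follows that $M_+^Z$ is infinite. Indeed, for the prime-to-$p$ part of $\mathbb Z/r$, invariants and coinvariants agree, and they form an infinite $p$-group of finite exponent. Its elements of order dividing $p$ form an infinite vector space, in which a cyclic $p$-group has infinitely many fixed vectors. If $N=Z$, then (5.1) and Lemma 5.1 finish the proof.

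Otherwise $N/Z=C_2$. By [DQR], the $p$-part of (5.2) is $\pi_n(\mathcal N(Y)_{hC_2})$. The splitting (2.1) passes to $\mathcal N_0(Y)$, and $C_2$ interchanges the two summands. So $\mathcal N_0(Y)$ has no higher $C_2$-homology, and
$$\pi_n(\mathcal N(Y)_{hC_2})=\mathcal N_n(Y)_{C_2}\qquad(n=0,1).$$
Take $U_r=E(N/(W\times\langle z\rangle))$. Then the idempotents, the map of Lemma 5.1, and the maps (5.1) are $C_2$-equivariant, and $C_2$ interchanges $M_+$ and $M_-$. Hence $(A_0)_{C_2}\cong(M_+)_Z$, and $(A_1)_{C_2}$ surjects onto $M_+^Z$. A map with finite kernel and cokernel keeps this property on $C_2$-coinvariants. This finishes the proof. ∎

### Proof of Corollary D

By [LPW, Theorem C], a group $NK_n(\mathbb ZF,\alpha)$ of finite exponent has the form $B^{(\infty)}$ with $B$ finite. So the first sentence follows from Theorem B.

In dimension three, $Wh(\Gamma)=\mathrm{Nil}_1(\Gamma)$. For $n\le1$, $\mathrm{Nil}_n(\Gamma)$ is the sum, over orbits of lines, of the Nil groups of the line stabilizers [AO; FO, §5]. A line with pointwise stabilizer $F$ contributes one or two copies of some $NK_n(\mathbb ZF,\alpha)$ [DQR].

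Here $F$ is $C_k$ or $D_k$ with $k\in\{1,2,3,4,6\}$. So Theorem B gives the exact exponent of the contribution. It is 4 for $D_4$, it is 2 for $C_4$, $D_2$ and $D_6$, and it is 1 otherwise.

It remains to show that a line fixed by $D_4$ forces a line with pointwise stabilizer $D_2$. Take the first line to be the vertical axis. The horizontal translations in $\Gamma$ form a square lattice. Let $v$ be a shortest nonzero vector in it. Two perpendicular reflections in $\Gamma$ fix the vertical line through $v/2$. If its pointwise stabilizer were larger than $D_2$, it would contain a quarter turn. Composing this with the opposite quarter turn about the axis would give a horizontal translation of length $|v|/\sqrt2$, which is impossible. ∎

## 6. Higher degrees

From now on $\alpha=1$ and $\Lambda=\mathbb Z_pG$. Let $\mathbb T=B\langle t\rangle$. This is a second circle, distinct from the circle $S^1$ that rotates loops. Let $L=\coprod_{w\ge1}L_w$ be the space of loops of positive degree in $\mathbb T$. For a connective cyclotomic spectrum $E$, put
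$$N(E)=\Sigma^{-1}TC(E\otimes\mathbb S[L]).$$
The proof of Proposition 2.1, applied to polynomial rings, gives
$$NK(\Lambda)\simeq N(D),\qquad D=\operatorname{cofib}\big(THH(\Lambda,J)\to THH(\mathfrak H,J')\big).$$
The boundary map $D\to\Sigma THH(\Lambda)$ induces the cyclotomic trace, up to sign.

The circle $\mathbb T$ acts on $L$ by translation, with quotient the discrete set $\mathbb N=\{1,2,\dots\}$. By (T1),
$$\bar N(E):=N(E)_{h\mathbb T}=\Sigma^{-1}TC(E\otimes\mathbb S[\mathbb N]).$$
The substitution $t\mapsto t^p$ induces endomorphisms $v$ of $N(E)$ and $\bar N(E)$. It has degree $p$ on $\mathbb T$ and sends $w$ to $pw$ in $\mathbb N$. Dividing out the weights $w>1$ and applying (T2) gives a natural map $\bar N(E)\to E_{hS^1}$, which we call the *weight one component*.

### 6.1. Detection

Fix the following data:

- a subgroup $H\le G$;
- an element $g\in H$ that is not a $p$th power in $H$;
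- a homomorphism $\chi:C_H(g)\to\mathbb Z/q$ with $\chi(g)=1$, where $q$ is a power of $p$.

Let $Q=\mathbb Z_p[B\mathbb Z/q]$. Let $S^1=B\mathbb Z$ act on it through $\mathbb Z\to\mathbb Z/q$, and give it the null Frobenius. The component of $g$ in $LBH$ is not in the image of $p$-fold iteration. By (T4), it therefore defines a quotient of $THH(\mathbb Z_pH)$ with null Frobenius. Restricting to $H$, projecting to this quotient, and applying $\chi$ and $THH(\mathbb Z_p)\to\mathbb Z_p$ gives a cyclotomic map
$$\rho:THH(\Lambda)\to Q.$$

By (T2), $N(Q)$ and $\bar N(Q)$ split by weight. The weight $w$ part of $N(Q)$ is $\mathbb Z_p[B\Delta_w]$, where
$$\Delta_w=(\mathbb Z/q\times\mathbb Z)/\langle(1,w)\rangle$$
is cyclic of order $qw$, generated by $t$. The weight $w$ part of $\bar N(Q)$ is $Q_{hS^1}=\mathbb Z_p[B\widetilde S^1]$, where $\widetilde S^1\to S^1$ is the $q$-fold cover. The map $B\Delta_w\to B\widetilde S^1$ is a $\mathbb T$-bundle with Euler class $\pm qw$.

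The homotopy groups of $\bar N(D)$ are torsion. So the composite $D\to\Sigma THH(\Lambda)\to\Sigma Q$ defines, for each weight $w$, a homomorphism
$$\lambda_w:\pi_{2i}\bar N(D)=\pi_{2i+1}(\bar N(D);\mathbb Q_p/\mathbb Z_p)\longrightarrow H_{2i}(B\widetilde S^1;\mathbb Q_p/\mathbb Z_p)=\mathbb Q_p/\mathbb Z_p.$$
These satisfy $\lambda_{pw}(vy)=\lambda_w(y)$.

**Lemma 6.1.** Suppose that $\lambda_1(y)$ has order $p^s>1$ for some $y\in\pi_{2i}\bar N(D)$. Then $NK_{2i}(\Lambda)$ and $NK_{2i+1}(\Lambda)$ both contain elements of order at least $p^s$.

*Proof.* Choose $b$ such that $p^b$ kills $\pi_jN(D)$ for $j\le2i+2$. In the homotopy orbit spectral sequence for $\bar N(D)$, the map $v$ acts on $H_{2j}(B\mathbb T)\otimes\pi_*N(D)$ as $p^j\otimes v$. In total degree $2i$ it is therefore nilpotent on the terms with $j>0$. So for large $k$, $v^ky$ is the image of some $x\in\pi_{2i}N(D)$. With $w=p^k$, the element $\lambda_w(v^ky)$ has order $p^s$. This settles degree $2i$.

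Take $k\ge2b$, and lift $x$ under the Bockstein to $\tilde x\in\pi_{2i+1}(N(D);\mathbb Z/p^b)$. The Gysin sequence gives isomorphisms
$$H_{2i}(\Delta_w;\mathbb Z/p^b)\xrightarrow{\ \cong\ }H_{2i}(B\widetilde S^1;\mathbb Z/p^b)\xrightarrow{\ \cong\ }H_{2i+1}(\Delta_w;\mathbb Z/p^b).$$
Their composite is the operator $d$ given by the fundamental class of $\mathbb T$. So the image of $d\tilde x$ in the last group has order $p^s$.

Suppose that $p^{s-1}dx=0$ in $\pi_{2i+1}N(D)$. Then $p^{s-1}d\tilde x$ is the reduction of a class in $\pi_{2i+2}N(D)$. The image of that class in $H_{2i+1}(\Delta_w;\mathbb Z_p)=\mathbb Z/qw$ is killed by $p^b$. Since $p^{2b}\mid w$, this image is divisible by $p^b$, so it reduces to zero. This is a contradiction. Hence $dx$ has order at least $p^s$. ∎

### 6.2. Classes of large order

Let $b_i$ denote the standard generator of $H_{2i}(BS^1;\mathbb Z_p)$. Put $E_0=\operatorname{fib}(THH(\mathbb Z_p)\to THH(\mathbb F_p))$.

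**Lemma 6.2.** There is a class $u\in\pi_{2i}\bar N(E_0)$ whose weight one component maps to $p^{i+1}i!\,b_i$ under $E_0\to THH(\mathbb Z_p)\to\mathbb Z_p$.

*Proof.* The spectrum $\mathbb S[\mathbb N]$ has trivial $S^1$-action, and $v$ lifts its Frobenius. By [BHM], in the form [NS, Proposition IV.3.4], there is a natural cartesian square
$$\begin{array}{ccc}TC(\mathbb S[\mathbb N])&\to&\Sigma\,\mathbb S[\mathbb N\times BS^1]\\ \downarrow&&\downarrow{\scriptstyle\text{transfer}}\\ \mathbb S[\mathbb N]&\xrightarrow{1-v}&\mathbb S[\mathbb N].\end{array}$$
Let $\beta\in\pi_2\mathbb S[BS^1]$ be the class of $\mathbb{CP}^1$. Its Pontryagin power $\beta^i$ has Hurewicz image $i!\,b_i$. Place $\beta^i$ in weight one. The transfer of $(1-v)\beta^i$ lies in the image of $1-v$. So there is a class $u'\in\pi_{2i}\bar N(\mathbb S)$ with weight one component $\beta^i$.

Next recall the calculation for $\mathbb F_p$ in [NS, §IV.4]. The homotopy fixed points and the Tate construction of $THH(\mathbb F_p)$ have even homotopy groups. In degree $2i+2$ both are $\mathbb Z_p$, the map $\mathrm{can}$ is multiplication by $p^{i+1}$, and $\varphi$ is multiplication by a unit $c$. It follows that $\pi_{2i}\bar N(THH(\mathbb F_p))$ is the cokernel of $p^{i+1}-cv$ on the $p$-completion of $\mathbb Z_p[\mathbb N]$.

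Therefore the image of $(p^{i+1}-cv)u'$ in $\pi_{2i}\bar N(THH(\mathbb Z_p))$ lifts to $\bar N(E_0)$. As $v$ raises weights, its weight one component is the image of $p^{i+1}\beta^i$. ∎

**Proof of Theorem B(3).** Take $H=A$ and let $g\in A$ have order $q$. Then $g$ generates a direct factor of $A$. So it is not a $p$th power in $A$, and a suitable $\chi$ exists.

A hereditary order contains the central idempotents, so $\mathbb Z_pe_G$ is a factor of $\mathfrak H$. This gives maps $E_0\to THH(\mathfrak H,J')\to D$. Let $y\in\pi_{2i}\bar N(D)$ be the image of $u$. We compute $\lambda_1(y)$ from weight one components.

Rationally, both $THH(\Lambda,J)$ and $THH(\mathfrak H,J')$ are $HH_0(\mathbb Q_pG)$, concentrated in degree zero. The weight one component of $u$ becomes
$$p^{i+1}i!\;e_G\otimes b_i\in HH_0(\mathbb Q_pG)\otimes H_{2i}(BS^1).$$
By the cofibre sequence defining $D$, we obtain $\lambda_1(y)$, up to sign, by applying $\rho$ to this rational class and reducing modulo $H_{2i}(B\widetilde S^1;\mathbb Z_p)$.

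The class $e_G$ is the Hattori–Stallings rank of the trivial module. So it restricts to $e_A$, whose coefficient at $g$ is $1/|A|$. The generator of $H_{2i}(B\widetilde S^1)$ maps to $q^ib_i$. Hence
$$\lambda_1(y)=\pm\frac{p^{i+1}\,i!}{|A|\,q^i}\in\mathbb Q_p/\mathbb Z_p.$$
Lemma 6.1 completes the proof. ∎

### 6.3. Classes from Tate cohomology

For groups with no element of order $p^2$ we need a second construction.

**Lemma 6.3.** Let $n\ge2$ and $\xi\in H_{n-1}(G;\mathbb Z_p)$. Let $\xi'$ be its image under the map
$$H_{n-1}(G;\mathbb Z_p)=HH_{n-1}(\Lambda;\mathbb Z_p)\to HH_{n-1}(\Lambda)$$
induced by $1\mapsto\sum_{h\in G}h$. Then there is a class in $NK_n(\Lambda)$ whose Dennis trace in weight one has $dt$-coefficient $\pm\xi'$.

*Proof.* Take Hochschild homology over $\mathbb Z_p$. Put $\mathcal P=\operatorname{Perf}(\Lambda)$, $\mathcal D=D^b(\Lambda)$ and $\mathcal S=\mathcal D/\mathcal P$. The localization sequence
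$$HH(\mathcal P)\to HH(\mathcal D)\to HH(\mathcal S)$$
arises by applying $HH(\mathcal D;-)$ to the cofibre sequence of bimodules $\mathcal D\otimes_{\mathcal P}\mathcal D\to\mathcal D\to\mathcal S$. Evaluating these bimodules at the trivial module $\mathbb Z_p$ gives the norm sequence
$$(\mathbb Z_p)_{hG}\to(\mathbb Z_p)^{hG}\to R:=\operatorname{End}_{\mathcal S}(\mathbb Z_p),$$
which maps to the localization sequence.

On the first terms this map is induced by the evaluation $\mathbb Z_p\otimes R\operatorname{Hom}_\Lambda(\mathbb Z_p,\Lambda)\to\Lambda$. That evaluation is $1\mapsto\sum h$. For $n\ge2$ we have $\pi_nR=H_{n-1}(G;\mathbb Z_p)$. So the composite
$$\pi_nR\to HH_n(\mathcal S)\xrightarrow{\partial}HH_{n-1}(\Lambda)$$
sends $\xi$ to $\xi'$.

The element $1+\xi t\in\pi_nGL_1(R[t])$ defines a class in $NK_{n+1}(\mathcal S)$. The Dennis trace of a unit $u$ is $u^{-1}du$. For $u=1+\xi t$ its weight one part is $d(\xi t)$, whose $dt$-coefficient is $\pm\xi$. The trace commutes with boundary maps, so the boundary of this class in $NK_n(\Lambda)$ is as required. ∎

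**Proof of Theorem A for $n\ge2$.** Let $G\ne1$, and write $n=2i$ or $n=2i+1$ with $i\ge1$. If $G$ has an element of order $p^2$ for some prime $p$, then B(3) gives an element of order at least $p^{i+1}/(i!)_p>1$.

Otherwise the exponent of $G$ is square-free. We claim that for some $p$ there is an element $g$ of order $p$ such that

- $g$ is conjugate to no other element of $\langle g\rangle$;
- some homomorphism $\chi:C_G(g)\to\mathbb Z/p$ has $\chi(g)=1$.

If $|G|$ is even, take an involution $g$. A Sylow 2-subgroup $P\ni g$ is elementary abelian, so it lies in $C_G(g)$. The transfer $C_G(g)\to P$ sends the central element $g$ to $g^{[C_G(g):P]}=g$, and this gives $\chi$.

If $|G|$ is odd, then $G$ is solvable by the Feit–Thompson theorem, so there is a surjection $\chi:G\to\mathbb Z/p$ for some $p$. Take a $p$-element $g$ with $\chi(g)=1$. This proves the claim.

The element $g$ is not a $p$th power, so §6.1 applies with $H=G$ and $q=p$. Apply Lemma 6.3 to the group $\langle g\rangle$ and a generator $\xi$ of $H_{2i-1}(\langle g\rangle)\cong\mathbb Z/p$. Here $\xi'=\sum_{h\in\langle g\rangle}h\otimes\xi$. Induce the resulting class to obtain $y\in NK_{2i}(\Lambda)$.

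The map $\rho$ keeps only the term $h=g$, and $\chi_*\xi\ne0$. The weight one part of the Dennis trace factors through the weight one quotient of $TC$. So $y$ has nonzero image in the weight one part of $\pi_{2i-1}N(Q)$, which is $H_{2i-1}(\Delta_1)$. Finally,
$$H_{2i-1}(\Delta_1)\cong H_{2i}(\Delta_1;\mathbb Q_p/\mathbb Z_p)\hookrightarrow H_{2i}(B\widetilde S^1;\mathbb Q_p/\mathbb Z_p)$$
by the Bockstein and Gysin sequences. Thus $\lambda_1$ is nonzero on the image of $y$ in $\pi_{2i}\bar N(D)$. By Lemma 6.1, both $NK_{2i}(\Lambda)$ and $NK_{2i+1}(\Lambda)$ are nonzero. ∎

## References

- [AO] A. Alves, P. Ontaneda, A formula for the Whitehead group of a three-dimensional crystallographic group, *Topology* 45 (2006).
- [Ba] A. Bartels, On the domain of the assembly map in algebraic K-theory, *Algebr. Geom. Topol.* 3 (2003).
- [BL] A. Bartels, W. Lück, Induction theorems and isomorphism conjectures for K- and L-theory, *Forum Math.* 19 (2007).
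- [BLR] A. Bartels, W. Lück, H. Reich, The K-theoretic Farrell–Jones conjecture for hyperbolic groups, *Invent. Math.* 172 (2008).
- [BM] H. Bass, M. P. Murthy, Grothendieck groups and Picard groups of abelian group rings, *Ann. of Math.* 86 (1967).
- [BHM] M. Bökstedt, W. C. Hsiang, I. Madsen, The cyclotomic trace and algebraic K-theory of spaces, *Invent. Math.* 111 (1993).
- [CPT] T. Chinburg, G. Pappas, M. J. Taylor, with an appendix by M. Morrow, The Nil K-groups of finite groups, arXiv:2609.13908.
- [CMM] D. Clausen, A. Mathew, M. Morrow, K-theory and topological cyclic homology of henselian pairs, *J. Amer. Math. Soc.* 34 (2021).
- [CdS] F. Connolly, M. da Silva, The groups $N^rK_0(\mathbb Z\pi)$ are finitely generated $\mathbb Z[\mathbb N^r]$-modules if $\pi$ is a finite group, *K-Theory* 9 (1995).
- [CR] C. Curtis, I. Reiner, *Methods of Representation Theory II*, Wiley, 1987.
- [DQR] J. Davis, F. Quinn, H. Reich, Algebraic K-theory over the infinite dihedral group: a controlled topology approach, *J. Topol.* 4 (2011).
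- [FO] D. Farley, I. J. Ortiz, The lower algebraic K-theory of split three-dimensional crystallographic groups, arXiv:1211.2024.
- [FJ] F. T. Farrell, L. E. Jones, The lower algebraic K-theory of virtually infinite cyclic groups, *K-Theory* 9 (1995).
- [GH] T. Geisser, L. Hesselholt, Bi-relative algebraic K-theory and topological cyclic homology, *Invent. Math.* 166 (2006).
- [Gr] J. Grunewald, The behavior of Nil-groups under localization and the relative assembly map, *Topology* 47 (2008).
- [HL] I. Hambleton, W. Lück, Induction and computation of Bass Nil groups for finite groups, *Pure Appl. Math. Q.* 8 (2012).
- [Ha] D. Harmon, $NK_1$ of finite groups, *Proc. Amer. Math. Soc.* 100 (1987).
- [JP] D. Juan-Pineda, On higher nil groups of group rings, *Homology Homotopy Appl.* 9 (2007).
- [JPR] D. Juan-Pineda, R. Ramos, On the vanishing of twisted nil groups, *J. K-Theory* 3 (2009).
- [LPW] J.-F. Lafont, S. Prassidis, K. Wang, Revisiting Farrell's nonfiniteness of Nil, *Ann. K-Theory* 1 (2016).
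- [LT] M. Land, G. Tamme, On the K-theory of pullbacks, *Ann. of Math.* 190 (2019).
- [LS] W. Lück, W. Steimle, A twisted Bass–Heller–Swan decomposition for the algebraic K-theory of additive categories, *Forum Math.* 28 (2016).
- [LW] W. Lück, M. Weiermann, On the classifying space of the family of virtually cyclic subgroups, *Pure Appl. Math. Q.* 8 (2012).
- [Ni] J. Nicholson, Simple homotopy types of manifolds with abelian fundamental group, arXiv:2612.00122.
- [NS] T. Nikolaus, P. Scholze, On topological cyclic homology, *Acta Math.* 221 (2018).
- [Ol] R. Oliver, *Whitehead Groups of Finite Groups*, Cambridge Univ. Press, 1988.
- [Qu] F. Quinn, Algebraic K-theory over virtually abelian groups, *J. Pure Appl. Algebra* 216 (2012).
- [Re] I. Reiner, *Maximal Orders*, Academic Press, 1975.
- [Sw] R. Swan, Excision in algebraic K-theory, *J. Pure Appl. Algebra* 1 (1971).
- [We1] C. Weibel, $NK_0$ and $NK_1$ of the groups $C_4$ and $D_4$, *Comment. Math. Helv.* 84 (2009).
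- [We2] C. Weibel, *The K-book*, Amer. Math. Soc., 2013.
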